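\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\w}{\omega}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{\bf Thermalisation and Periodic Driving of an Interacting Impurity in the Isotropic XY Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the isotropic XY chain with an interacting impurity: a $\sigma^z\sigma^z$ bond, a finite XXZ segment, an Anderson impurity or a generic even local term. For every non-zero value of the interaction we prove that no mode stays bound to the impurity at positive temperature. The undriven chain then returns to equilibrium. Under a periodic transverse field it absorbs energy at a strictly positive rate, at all frequencies and amplitudes, and the long time limit, taken in the mean, commutes with the adiabatic limit.
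\end{abstract}

\section{Introduction}

An impurity in an infinite thermal medium is expected to forget how it was prepared. On a lattice there is an obstruction, since the excitations of the medium have a bounded band of energies. A level outside the band cannot decay by emitting one of them, and a fast forcing cannot be absorbed by one of them. This is why a magnetic impurity in the isotropic XY chain fails to thermalise \cite{ABGM}.

We show that the obstruction disappears when the impurity interacts. The simplest example is
\begin{equation}\label{spin}
H(t)=\frac12\sum_{j\in\Z}\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}\big)+\frac U4\,\sigma^z_0\sigma^z_1+\frac12\,v(\w t)\,\sigma^z_0 ,
\end{equation}
with $v$ smooth and $2\pi$-periodic. For $U=0$ this is the model of Corsi and Genovese \cite{CG1,CG2}, who proved synchronisation with a weak forcing. In \cite{CG1} they point to the lack of ergodicity of such models and leave open whether the long time limit commutes with $\w\to0$. We address both issues for all $U\neq0$, with no smallness condition on any parameter.

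\subsection{Fermionic set up}

The Jordan--Wigner transformation identifies the even spin observables with the even part of the CAR algebra $\fA$ generated by $c_x$, $x\in\Z$. We work in $\fA$ and \emph{all states are assumed even}. We put $n_x=c_x^*c_x$ and $c(f)=\sum_x\overline{f(x)}c_x$, and $\fA_I$ is the algebra of the sites in $I$.

The impurity occupies $\Lambda=\{0,\dots,\ell\}$, $\ell\ge1$. Let $h$ be the adjacency operator on $\fh=\ell^2(\Z\setminus\Lambda)$. It describes two half-lines and has spectrum $[-2,2]$. With $H_0$ its second quantisation, the Hamiltonian is $H(t)=H_0+V(\w t)$, where
\begin{equation}\label{ham}
V(\f)=g\,(c_{-1}^*c_0+c_{\ell+1}^*c_\ell+\mathrm{h.c.})+P+\sum_{x\in\Lambda}v_x(\f)\,n_x .
\end{equation}
Here $\w>0$, $g\in\R\setminus\{0\}$, $P\in\fA_\Lambda$ is even and self-adjoint, and the fields $v_x$ are real, smooth and $2\pi$-periodic. The dynamics is the family of automorphisms defined by $\tau_0=\mathrm{id}$ and $\partial_t\tau_tX=\tau_t(i[H(t),X])$ for local $X$. A state $\rho$ evolves into $\rho_t=\rho\circ\tau_t$, and the work done on it up to time $T$ is
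\[
W(T)=\w\int_0^T\rho_t\big(V'(\w t)\big)\dd t .
\]

Fix an inverse temperature $\beta\in[0,\infty)$. Let $G^\circ$, $G_\f$ and $\bar G$ be the $\beta$-KMS states of $H_0$, $H_0+V(\f)$ and $H_0+\bar V$, where $\bar V$ is the mean of $V$. They are unique and mutually normal \cite[\S\S5.2.4, 5.4.1]{BR}. For $\beta=0$ they all equal the normalised trace. We call a state \emph{normal} if it is normal with respect to $G^\circ$. Examples are the Gibbs state of the homogeneous chain and its local perturbations.

The graded bracket $[X,Y\}$ is the anticommutator if $X$ and $Y$ are both odd, and the commutator otherwise. \emph{Rapid decay} means decay faster than any power.

\subsection{Main result}

We treat three kinds of impurity.

\medskip\noindent
{\bf (a)} {\it The XXZ segment}:
\[
P=\sum_{x=0}^{\ell-1}\big(g_x(c_x^*c_{x+1}+c_{x+1}^*c_x)+U_xn_xn_{x+1}\big),
\]
with real coefficients, all $g_x\ne0$ and at least one $U_x\neq0$. This contains \eqref{spin} with $U\neq 0$.

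\medskip\noindent
{\bf (b)} {\it The Anderson impurity}: $\ell=1$ and $P=Un_0n_1$ with $U\neq0$. The sites $x\le0$ and $x\geq1$ carry the two spin species of a dot attached to a tight-binding lead.

\medskip\noindent
{\bf (c)} {\it The generic impurity}. Write $P=n_0A+c_0^*B+B^*c_0+C$ with $A,B,C\in\fA_{[1,\ell]}$, where $A,C$ are even and self-adjoint and $B$ is odd. Diagonalise the matrix $A$ in an orthonormal basis of vectors of definite parity, with eigenvalues $\lambda_i$. We require that, as $(i,j)$ runs over the ordered pairs of opposite parity, the differences $\lambda_i-\lambda_j$ are distinct and $B_{ij}\neq0$.

\medskip
For each $\ell$, condition {\bf (c)} defines an open dense set of $P$ of full Lebesgue measure, invariant under multiplication by non-zero real numbers.

\begin{theorem}
Assume {\bf (a)}, {\bf (b)} or {\bf (c)}. Let $\rho$ be a normal state and $X\in\fA$.
\begin{itemize}
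\item[(i)] Suppose that the fields are constant, or that $\beta=0$, so that $G=G_\f$ is invariant. In the GNS representation of $G$, the unitary implementing $\tau_{2\pi/\w}$ has purely absolutely continuous spectrum on the orthogonal complement of the cyclic vector. For constant fields so does the Liouvillean. Moreover
\[
\lim_{t\to\infty}\rho_t(X)=G(X).
\]
\item[(ii)] Let $\beta>0$ and suppose that some $v_x$ is not constant. For every $\w>0$ there is $w>0$, independent of $\rho$, such that
\[
\liminf_{T\to\infty}\,W(T)/T\ge w .
\]
\item[(iii)] Let $\beta>0$. Then
\begin{align}
\lim_{\w\to0}\ \sup_{\f\in[0,2\pi]}\ \limsup_{N\to\infty}\ \frac1N\sum_{n=1}^N\big|\rho_{(\f+2\pi n)/\w}(X)-G_\f(X)\big|&=0,\label{low}\\
\lim_{\w\to\infty}\ \limsup_{T\to\infty}\ \frac1T\int_0^T\big|\rho_t(X)-\bar G(X)\big|\dd t&=0 .\label{high}
\end{align}
\end{itemize}
\end{theorem}

By (i) each frozen system is ergodic. The isothermal adiabatic theorem \cite{JP14} then says that a state started at $G_0$ follows $G_\f$ when $\w\to0$ with a fixed number of cycles. In \eqref{low} the number of cycles goes to infinity first and the outcome is the same. In this sense the two limits commute.

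\begin{rmk}
Some hypothesis on $P$ is needed. If $H$ is quadratic and has a bound state, the occupation of that state is conserved and (i) is false. Conjugating $H$ by an even unitary supported in the interior of $\Lambda$ gives non-quadratic counterexamples.
\end{rmk}

\begin{rmk}
We obtain no rates of convergence. For a non-constant field with fixed $\w$ and $\beta>0$, we do not prove that $\rho_t$ converges to a unique periodic orbit.
\end{rmk}

\subsection{Discussion and summary}

Return to equilibrium for local perturbations of free fermions and of the XY chain goes back to \cite{ABGM,Rob,Ar,HR}; see \cite{RE} for recent work on its failure with quadratic impurities. For non-quadratic perturbations the two standard methods are perturbative. The Dyson series \cite{BM,FMU,CMP} needs a weak interaction and a dispersive estimate, which excludes bound states. The closest setting to ours is that of Cornean, Moldoveanu and Pillet \cite{CMP}. The spectral analysis of the Liouvillean \cite{JP96,BFS}, extended to periodic forcing in \cite{AF}, needs weak coupling and a Fermi golden rule condition. That condition fails for levels outside the band, and the order at which a deep level can decay grows with its energy. Ergodicity at arbitrary coupling was proved in \cite{JP98} for classical systems, with reservoirs that respond at all frequencies. To our knowledge (i) is new for \eqref{spin} and for the Anderson model, and in the presence of bound states it is new even for small $U$.

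For driven free chains, Gamayun et al.\ \cite{Gam} found that the heating rate vanishes identically once $\w$ exceeds the bandwidth. For interacting systems there are exponentially small upper bounds at high frequency \cite{ADH}. Agarwala and Sen \cite{AS} asked whether heating continues indefinitely when interaction and forcing are both confined to a small region. By (ii), at positive temperature the absorption of energy never stops.

The main step of the proof is algebraic. The frequencies of $c_0(t)$ inside the band are differences of outgoing and incoming fields. So, modulo the algebra generated by these fields, $c_0(t)$ has the spectral gap $(-2,2)$. A bracket with an incoming field widens such a gap by $2$ on each side, and by causality so does a bracket with $c_0$ or its time derivatives. For free fermions these brackets end in scalars. With an interaction some field reproduces itself under them, and its gap must be the whole line.

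The use of locality and analyticity on a spectral gap is in the spirit of the theorems of Greenberg and Aks in quantum field theory \cite{Gr,Aks}. Asymptotic fields as a spectral tool go back to H\o egh-Krohn \cite{HK} and, for impurities, to Hepp \cite{Hepp}. The entropy count in Lemma \ref{count} is modelled on Nayak's bound for random access codes \cite{Nay}.

In Section \ref{sec:fields} we prove that the asymptotic fields generate $\fA$. In Section \ref{sec:thermal} we classify the states in which they are in equilibrium and prove (i). In Section \ref{sec:finite} we show that small entropy production leads to such states, which gives (ii) and (iii). An auxiliary channel is constructed in Appendix \ref{app}.

\section{The asymptotic fields}\label{sec:fields}

We shall need to compare two dynamics, so we allow the fields to take central values. Let $K$ be the Hamiltonian with all $v_x=0$, and let $\fB$ be a unital $C^*$-algebra. A \emph{solution} in $\fB$ consists of unital $*$-homomorphisms $\pi_t:\fA\to\fB$ and central self-adjoint elements $z_x(t)\in\fB$ such that $c_x(t):=\pi_t(c_x)$ satisfies
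\begin{equation}\label{eom}
i\dot c_x(t)=\pi_t([c_x,K])+z_x(t)c_x(t).
\end{equation}
The $z_x$ are assumed bounded with all their derivatives, and zero for $x\notin\Lambda$. The basic example is $\pi_t=\tau_t$, $z_x(t)=v_x(\w t)$.

Let $\cD\subset\fh$ be the span of the vectors $\psi(h)\delta_{-1}$ and $\psi(h)\delta_{\ell+1}$ with $\psi\in C_c^\infty(-2,2)$. For $f\in\cD$ set
\[
f_t=e^{-ith}f,\qquad a_t(f)=\pi_t(c(f_t)).
\]
This section is devoted to the following statement.

\begin{prop}\label{generate}
The norm limits $a_\pm(f)=\lim_{t\to\pm\infty}a_t(f)$ exist for $f\in\cD$. Under {\bf (a)}, {\bf (b)} or {\bf (c)}, the unital $C^*$-algebra $\fN$ generated by all the $a_+(f)$ and $a_-(f)$ contains $c_x(t)$ and $z_x(t)$ for all $x$ and $t$.
\end{prop}

\subsection{Set up}

Let $\cS_r$ be the space of functions $t\mapsto\int\psi(E)e^{itE}\dd E$ with $\psi\in C_c^\infty(-r,r)$. We write the formulas for the left half-line; those for the right one are the same with $c_\ell$ in place of $c_0$.

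Take $f=\psi(h)\delta_{-1}$ and put $k_x(t)=\overline{f_t(x)}$ and $k=k_{-1}$. The spectral measure of $\delta_{-1}$ is the semicircle law, so
\[
k(t)=\frac1{2\pi}\int\overline{\psi(E)}\,e^{itE}\sqrt{4-E^2}\dd E ,
\]
and $k$ ranges over all of $\cS_2$. We have $-i\dot k_x=k_{x-1}+k_{x+1}$ for $x<0$, with $k_0=0$. Hence $k_x=p_x(\partial_t)k$ for polynomials $p_x$ independent of $f$. The sine transform shows that $k_x(t)$ decays rapidly in $x$, locally uniformly in $t$. We may therefore differentiate $a_t(f)=\sum_xk_x(t)c_x(t)$ term by term, and \eqref{eom} gives
\begin{equation}\label{cook}
\partial_ta_t(f)=-ig\,k(t)\,c_0(t).
\end{equation}
Thus $a_t(f)$ converges rapidly as $t\to\pm\infty$. For each sign the limits obey the CAR, and
\begin{align}
a_+(f)-a_-(f)&=-ig\int k(t)c_0(t)\dd t,\label{inout}\\
a_-(f)&=\sum_{x<0}k_x(t)c_x(t)+ig\int_0^\infty k(t-u)c_0(t-u)\dd u\qquad(t\in\R).\label{retard}
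\end{align}

A \emph{polynomial} is a finite sum $F(t)=\sum_j\alpha_j(t)\pi_t(X_j)$. Here the $X_j$ are local and have a common parity, and the $\alpha_j$ are central and bounded with all their derivatives. Adjoints, brackets and time derivatives of polynomials are polynomials. In this section we often write $X$ for the polynomial $\pi_t(X)$.

Let $\cZ_r$ be the set of polynomials $F$ such that
\[
\int\eta(t)F(t)\dd t\in\fN\qquad\text{for all }\eta\in\cS_r .
\]
These sets decrease with $r$ and are stable under adjoints and time derivatives. By \eqref{inout}, $c_0,c_\ell\in\cZ_2$. If $F\in\cZ_\infty:=\bigcap_r\cZ_r$, an approximate identity shows that $F(t)\in\fN$ for all $t$.

\subsection{Widening the gap}

We call a polynomial $Y$ \emph{raising} if $F\in\cZ_r$ implies $[Y,F\}\in\cZ_{r+2}$, for every $r>0$. Raising polynomials of a given parity form a vector space. They are stable under adjoints and, by the Jacobi identity, under brackets. Central polynomials are trivially raising.

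\begin{lemma}\label{widen}
The polynomials $c_0$, $c_\ell$ and all their time derivatives are raising.
\end{lemma}

\begin{proof}
We treat $c_0$. Let $F\in\cZ_r$ and let $\xi$ be a bounded linear functional on $\fB$ which vanishes on $\fN$. Define a tempered distribution $\Gamma$ in the variables $(t,u)$ by
\begin{align*}
\langle\Gamma,\zeta\rangle={}&\sum_{x<0}\int\big(p_x(-\partial_u)\zeta\big)(t,0)\;\xi\big([c_x(t),F(t)\}\big)\dd t\\
&+ig\iint_{u>0}\zeta(t,u)\;\xi\big([c_0(t-u),F(t)\}\big)\dd u\dd t .
\end{align*}
The sum is finite because $F$ is local, and $\Gamma$ is supported in $u\ge0$. For $\zeta(t,u)=\eta(t)k(t-u)$ with $\eta\in\cS_r$ and $k\in\cS_2$, formula \eqref{retard} gives
\[
\langle\Gamma,\zeta\rangle=\xi\Big(\Big[a_-(f),\int\eta(t)F(t)\dd t\Big\}\Big)=0,
\]
since both entries of the bracket lie in $\fN$. Let $\hat\Gamma(p,q)=\langle\Gamma,e^{ipt+iqu}\rangle$ be the Fourier transform. Products of test functions are total, so $\hat\Gamma$ vanishes on the parallelogram
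\[
|p+q|<r,\qquad|q|<2 .
\]

Let $|p_0|<r+2$. The parallelogram contains an open rectangle $I\times J$ with $p_0\in I$. Take $\eta\in\cS_{r+2}$ with frequencies in $I$. Then $\psi\mapsto\langle\Gamma,\eta\otimes\psi\rangle$ is a tempered distribution supported in $[0,\infty)$. Its Fourier transform is the boundary value of a function holomorphic in a half-plane, and it vanishes on $J$. Hence it vanishes identically \cite[Theorem 2-17]{SW}. In particular
\[
\int\eta(t)\,\xi\big([c_0(t-u),F(t)\}\big)\dd t=0\qquad\text{for all }u>0 .
\]
By a partition of unity this holds for all $\eta\in\cS_{r+2}$. Now differentiate $n$ times in $u$ and let $u\downarrow0$. Since $\xi$ is arbitrary, the Hahn--Banach theorem gives $[\partial_t^nc_0,F\}\in\cZ_{r+2}$.
\end{proof}

\subsection{The role of the interaction}

We now prove, case by case, that $c_x(t)\in\fN$ for all $x\in\Lambda$ and all $t$.

\subsubsection{The Anderson impurity}

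Here $i\dot c_0=gc_{-1}+(Un_1+z_0)c_0$, so that $\{i\dot c_0,c_0^*\}=Un_1+z_0$. By Lemma \ref{widen}, $n_1$ is raising. Since $c_1\in\cZ_2$ and $[n_1,c_1]=-c_1$, induction gives $c_1\in\cZ_\infty$. By symmetry $c_0\in\cZ_\infty$.

\subsubsection{The XXZ segment}

Put $g_{-1}=g_\ell=g$ and $U_{-1}=U_\ell=0$. For $x\in\Lambda$,
\begin{equation}\label{xxz}
i\dot c_x=g_{x-1}c_{x-1}+g_xc_{x+1}+(z_x+U_{x-1}n_{x-1}+U_xn_{x+1})c_x .
\end{equation}
Let $m$ be the first index with $U_m\neq0$, and write $b=c_m$, $d=c_{m+1}$. The equations of motion at the sites $x<m$ are linear. Therefore the derivatives of $c_0$ of orders $m$ and $m+1$ are non-zero constant multiples of
\[
Y_1=b+\sum_{x<m}\alpha_xc_x,\qquad Y_2=g_md+U_m\,d^*d\,b+\sum_{x\le m}\alpha'_xc_x ,
\]
with finite sums and central coefficients. Both are raising and lie in $\cZ_2$. The CAR give
\[
\{Y_2,Y_1^*\}=U_m\,d^*d+\text{central},\qquad[d^*d,Y_2]=-g_md,\qquad[d^*d,d]=-d .
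\]
The first identity shows that $d^*d$ is raising, the second that $d\in\cZ_4$, and the third that $d\in\cZ_\infty$. Then also
\[
\{Y_2,d^*\}=g_m-U_m\,d^*b\in\cZ_\infty .
\]
So $d$ and $d^*b$ take values in $\fN$, and so does $b=[d,d^*b]$.

Suppose that $c_{x-1}$ and $c_x$ take values in $\fN$, with $m<x<\ell$. As $\fN$ is closed, $\dot c_x$ does too. By \eqref{xxz},
\[
R:=g_xc_{x+1}+(z_x+U_xn_{x+1})c_x\in\fN ,
\]
and hence $g_xc_{x+1}=R-\{R,c_x^*\}c_x\in\fN$. This step and its mirror image reach every site of $\Lambda$.

\subsubsection{The generic impurity}

Now $Y:=i\dot c_0=gc_{-1}+(A+z_0)c_0+B$ and $\{Y,c_0^*\}=A+z_0$, so $A$ is raising. Let $e_{ij}$ be the matrix units of the basis in {\bf (c)}, with $i,j$ of opposite parity. For $n\geq1$,
\[
\mathrm{ad}_A^n\,Y=\sum_{i,j}(\lambda_i-\lambda_j)^nB_{ij}e_{ij}\in\cZ_{2+2n}.
\]
The differences are distinct, and they are non-zero since $\lambda_i-\lambda_j\neq\lambda_j-\lambda_i$. Inverting a Vandermonde matrix, we write each $e_{ij}$ as a combination of these brackets with $n$ as large as we like. Thus $e_{ij}\in\cZ_\infty$. These elements generate $\fA_{[1,\ell]}$, so $\pi_t(\fA_{[1,\ell]})\subset\fN$. Next,
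\[
\{Y,e_{ij}\}=(\lambda_i-\lambda_j)\,c_0e_{ij}+\{B,e_{ij}\}\in\cZ_\infty ,
\]
whence $c_0e_{ij}\in\fN$ and $c_0e_{ii}=c_0e_{ij}e_{ji}\in\fN$. Summing over $i$ gives $c_0\in\fN$.

\subsection{End of the proof}

In all cases $\pi_t(\fA_\Lambda)\subset\fN$ for all $t$. By \eqref{eom}, for $x\in\Lambda$,
\[
z_xc_x+g\,\delta_{x,0}\,c_{-1}+g\,\delta_{x,\ell}\,c_{\ell+1}\in\fN .
\]
The anticommutator with $c_x^*$ gives $z_x\in\fN$, and then $c_{-1},c_{\ell+1}\in\fN$. The equations of motion on the half-lines give the remaining $c_x$ one after the other. Proposition \ref{generate} is proved. \qed

\section{Thermal states}\label{sec:thermal}

From now on $a_\pm(f)$ refers to $\pi_t=\tau_t$. We call \emph{generators} the operators $a_\pm(f)$, $f\in\cD$, and their adjoints. By Proposition \ref{generate}, words in the generators span a dense subalgebra of $\fA$. For $\zeta\in\mathbb C$ put
\[
\sigma_\zeta a_\pm(f)=a_\pm(e^{i\bar\zeta h}f),\qquad\sigma_\zeta a_\pm^*(f)=a_\pm^*(e^{i\zeta h}f).
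\]
We let $\sigma_\zeta$ act factor by factor on formal linear combinations of words. The result is entire in $\zeta$ and bounded on horizontal strips. A state $\nu$ is \emph{thermal for} $\tau$ if
\begin{equation}\label{kms}
\nu(aX)=\nu(X\,\sigma_{i\beta}a)\qquad\text{for all generators $a$ and all $X\in\fA$}.
\end{equation}
By evenness and by taking adjoints, it is enough to check this for odd $X$ and $a=a_\pm(f)$.

\begin{prop}\label{thermal}
Let $\beta>0$. If the fields are constant, $G$ is the only thermal state. Otherwise there is no thermal state.
\end{prop}

\begin{proof}
For constant fields $\tau$ is a group, so $\tau_ta=\sigma_ta$ for every generator. Then \eqref{kms} is equivalent to the KMS condition on a dense invariant $*$-algebra of entire elements, which characterises $G$.

Now let the fields be arbitrary and $\nu$ thermal. Let $p$ be a word. Applying \eqref{kms} to each factor in turn gives $\nu(\sigma_\zeta p)=\nu(\sigma_{\zeta+i\beta}p)$. By Liouville's theorem $\nu(\sigma_\zeta p)$ is constant. Since $\fA$ is simple, the GNS representation of $\nu$ is faithful. So for linear combinations $p,q$ of words,
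\[
\|p\|^2=\sup\{\nu(q^*p^*pq):\ \nu(q^*q)\le1\}.
\]
Hence $\|\sigma_sp\|=\|p\|$ for real $s$, and $\sigma_s$ defines an automorphism of $\fA$.

Fix $s$ and consider the solution in $\fA\oplus\fA$ given by
\[
\pi_t(X)=(\sigma_s\tau_tX,\ \tau_{t+s}X),\qquad z_x(t)=\big(v_x(\w t),\ v_x(\w t+\w s)\big).
\]
Both components of its asymptotic fields equal $a_\pm(e^{ish}f)$. So its algebra $\fN$ lies in the diagonal, and Proposition \ref{generate} gives $v_x(\w t)=v_x(\w t+\w s)$. As $s$ is arbitrary, the fields are constant.
\end{proof}

\begin{proof}[Proof of part (i)]
In both cases $G$ satisfies \eqref{kms}. Let $\Omega$ be its cyclic vector, $\mathfrak M$ the weak closure of $\fA$ and $\mathsf T=2\pi/\w$. Define $\mathsf UX\Omega=\tau_{\mathsf T}(X)\Omega$. By periodicity $\tau_{\mathsf T+t}=\tau_{\mathsf T}\tau_t$, so $\tau_ta=\sigma_ta$ for generators $a$ and $t\in\mathsf T\Z$.

Let $a$ be a generator and $X$ a local observable of parity $\epsilon\in\{0,1\}$. Set
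\[
Z=aX+(-1)^\epsilon X\,\sigma_{i\beta}a .
\]
By \eqref{kms}, $G(YZ)=G([Y,a\}X)$ for every $Y$ with the parity of $Z$. Take $Y=\tau_t(Z^*)$ with $t=n\mathsf T$, and let $t\to\pm\infty$ according to the sign carried by $a$. We expand $[Y,a\}$ by the Leibniz rule. The anticommutators of $a$ with the generators in $Y$ are rapidly decaying scalars. In $[\tau_tX^*,a\}$ we may replace $a_\pm(f)$ by $a_t(f)$ with a rapidly decaying error, and what remains decays rapidly because each $f_t(x)$ does.

So $\langle\mathsf U^nZ\Omega,Z\Omega\rangle$ is summable for one sign of $n$. By complex conjugation it is summable for both. Hence $Z\Omega$ belongs to the absolutely continuous subspace $\mathcal H_{\rm ac}$ of $\mathsf U$.

Let $\Xi\perp\mathcal H_{\rm ac}$ and $\xi(X)=\langle\Xi,X\Omega\rangle$. By continuity,
\begin{equation}\label{twist}
\xi(aX)=-(-1)^\epsilon\,\xi(X\,\sigma_{i\beta}a)
\end{equation}
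for all $X\in\fA$ of parity $\epsilon$. For a word $p$ of odd length this gives $\xi(\sigma_\zeta p)=-\xi(\sigma_{\zeta+i\beta}p)$. Thus $\xi(p)=0$, directly if $\beta=0$ and by Liouville's theorem if $\beta>0$. So $\xi$ is even, and by \eqref{twist} it satisfies \eqref{kms}.

If $\beta=0$, then $\xi$ is tracial, hence a multiple of $G$, and $\Xi\in\mathbb C\Omega$. If $\beta>0$, Liouville's theorem shows that $\xi$ is invariant under all $\tau_t$, so $\Xi$ is in the kernel of the Liouvillean. By the mean ergodic theorem this kernel is spanned by vectors $Y\Omega$ with $Y\in\mathfrak M$ positive and invariant. Such a vector is orthogonal to $\mathcal H_{\rm ac}$, so the functional $G(Y\,\cdot\,)$ is even and satisfies \eqref{kms}. It is positive because $Y$ lies in the centraliser of $G$. By Proposition \ref{thermal} it is a multiple of $G$, that is, $Y\Omega\in\mathbb C\Omega$. In both cases $\mathcal H_{\rm ac}=\Omega^\perp$. For constant fields $\mathsf U$ is an exponential of the Liouvillean, which then has the same absolutely continuous subspace.

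By the Riemann--Lebesgue lemma, for $Y\in\mathfrak M'$ with $\|Y\Omega\|=1$,
\[
\langle Y\Omega,\tau_{n\mathsf T}(X)Y\Omega\rangle=\langle Y^*Y\Omega,\mathsf U^nX\Omega\rangle\longrightarrow G(X).
\]
Every normal state is a norm limit of such vector functionals, since $\Omega$ is cyclic and separating. The convergence is uniform on the compact set $\{\tau_sX:0\le s\le\mathsf T\}$, which gives $\rho_t(X)\to G(X)$.
\end{proof}

\section{Finite time analysis}\label{sec:finite}

In this section $\beta>0$, and $S(\nu)\ge0$ is the relative entropy of $\nu$ with respect to $G^\circ$. Parts (ii) and (iii) will follow from Proposition \ref{thermal} and the next result, which holds for any $P$.

\begin{prop}\label{limit}
Let $\tau^k$, $k\geq1$, and $\tau$ be dynamics of the form \eqref{ham} with the same $g$ and $P$. Let $\rho^k$ be states and $\rho^k_t=\rho^k\circ\tau^k_t$. Let $I_k\subset[0,T_k]$ be sets of times at mutual distances at least $1$, with $|I_k|\to\infty$. Assume that
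\begin{gather}
S(\rho^k)+S(\rho^k_{T_k})=o(|I_k|),\label{h1}\\
\max_{t\in I_k}\big\|(\tau^k_t)^{-1}\tau^k_{t+s}X-\tau_sX\big\|\to0\qquad(s\in\R,\ X\in\fA).\label{h2}
\end{gather}
Then, along a subsequence, there are $t_k\in I_k$ such that $\rho^k_{t_k}$ converges weakly-$*$ to a state which is thermal for $\tau$.
\end{prop}

Besides monotonicity we use two facts about relative entropy. The first is the entropy production formula \cite{JP03}: for a unitary $u$ in the domain of $[H_0,\cdot\,]$,
\begin{equation}\label{ep}
S\big(\nu(u^*\cdot u)\big)=S(\nu)+\beta\,\nu(u^*[H_0,u]).
\end{equation}
Applied to the propagator in the interaction picture, it gives
\begin{equation}\label{balance}
S(\rho_T)=S(\rho)+\beta\big(W(T)+\rho(V(0))-\rho_T(V(\w T))\big).
\end{equation}
The second follows from Donald's identity and Pinsker's inequality \cite[Chapter 5]{OP}:
\begin{equation}\label{donald}
S\big(\tfrac12(\mu+\nu)\big)\le\tfrac12S(\mu)+\tfrac12S(\nu)-\tfrac18\|\mu-\nu\|^2 .
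\end{equation}

\subsection{An entropy count}

Fix $f\in\cD$ supported in one half-line. For $s\in\R$ and $R\le\infty$ define
\begin{gather*}
Z_s(X)=c(f_s)X-X\,c(e^{\beta h}f_s),\\
\Delta_{s,R}(\nu)=\sup\big\{|\nu(Z_s(X))|:\ X\in\fA_{[-R,R]}\text{ odd},\ \|X\|\le1\big\}.
\end{gather*}
The following lemma, proved in Appendix \ref{app}, replaces the wave packet $f_r$ by a thermal one at a small cost in entropy.

\begin{lemma}\label{channel}
For every $\delta>0$ there are parity preserving, unital, completely positive maps $\Phi_r$ on $\fA$, $r\in\R$, and a rapidly decaying function $\kappa$, such that:
\begin{itemize}
\item[(1)] $S(\nu\circ\Phi_r)\le S(\nu)+\delta$ for every state $\nu$;
\item[(2)] $\|\Phi_rZ_r(X)\|\le\delta\|X\|$ for every odd $X$;
\item[(3)] $\|\Phi_rZ_s(X)-Z_s(X)\|$ decays rapidly in $r$, for fixed $s$ and odd local $X$;
\item[(4)] if $r\ne0$ and $r(T-t)\ge0$, then for every choice of the fields and of $\w$,
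\[
\|\tau_T\Phi_{r+T-t}\tau_T^{-1}-\tau_t\Phi_r\tau_t^{-1}\|\le\kappa(r).
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{count}
There is a constant $C$, depending only on $f$ and $\beta$, with the following property. For every $\e>0$ there is $s_0>0$, and for every $|s|\ge s_0$ and $R<\infty$ there is an integer $M$, such that
\[
\sum_{t\in I}\Delta_{s,R}(\rho_t)^2\le C\,S(\rho_T)+\e|I|
\]
for every finite set $I$ of times at mutual distances at least $M$. Here $T\ge\max I$ if $s>0$, and $T\le\min I$ if $s<0$. The numbers $s_0$ and $M$ do not depend on $\rho$, on the fields or on $\w$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$ and choose $s_0$ so that $\kappa(r)\le\delta$ for $|r|\ge s_0$. Let $s\ge s_0$ and $I=\{t_1<\dots<t_n\}$. For $s\le-s_0$ the proof is the same, with $I$ listed in decreasing order. Constants $C$ depend only on $f$ and $\beta$.

Let $X_j$ attain the supremum in $\Delta_{s,R}(\rho_{t_j})$. We transport everything to time $T$ by setting
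\[
Z^j=Z_s(X_j),\qquad Y_j=\tau_T^{-1}\tau_{t_j}Z^j,\qquad\Phi^j=\Phi_{s+T-t_j}.
\]
Then $\|Y_j\|\le C$ and $|\rho_T(Y_j)|=\Delta_{s,R}(\rho_{t_j})$. For $i\le j$, property (4) with $t=t_j$ and $r=s+t_j-t_i$ gives
\[
\|\tau_T\Phi^iY_j-\tau_{t_j}\Phi_rZ^j\|\le C\kappa(r).
\]
For $i=j$ we combine this with (2). For $i<j$ we have $r\ge(j-i)M$ and use (3), which is uniform in $X_j$ because $\fA_{[-R,R]}$ has finite dimension. If $M$ is large we obtain
\begin{equation}\label{sep}
\|\Phi^jY_j\|\le C\delta,\qquad\sum_{i<j}\|\Phi^iY_j-Y_j\|\le\delta .
\end{equation}

Define states $\mu_j$ and numbers $d_j$ by
\[
\mu_0=\rho_T,\qquad\mu_j=\tfrac12(\mu_{j-1}+\mu_{j-1}\circ\Phi^j),\qquad d_j=\|\mu_{j-1}-\mu_{j-1}\circ\Phi^j\| .
\]
By \eqref{donald} and (1), $S(\mu_j)\le S(\mu_{j-1})+\delta/2-d_j^2/8$. Since $S(\mu_n)\ge0$,
\[
\sum_jd_j^2\le8S(\rho_T)+4n\delta .
\]
On the other hand, \eqref{sep} gives $|\mu_0(Y_j)-\mu_{j-1}(Y_j)|\le\delta$ and $|\mu_{j-1}(Y_j)|\le C(d_j+\delta)$. Hence $\Delta_{s,R}(\rho_{t_j})\le C(d_j+\delta)$. We square, sum over $j$ and take $\delta$ small.
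\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
The even states form a compact metrisable space. Along a subsequence, the empirical measures of $(\rho^k_t)_{t\in I_k}$ converge to a probability measure $m$.

Fix $f$, $\e$, $|s|\ge s_0$ and $R<\infty$. At most $|s|+1$ points of $I_k+s$ lie outside $[0,T_k]$. Split the others into $M$ sets with mutual distances at least $M$, and apply Lemma \ref{count} with $T=T_k$ or $T=0$. By \eqref{h1},
\[
\limsup_{k\to\infty}\frac1{|I_k|}\sum_{t\in I_k}\Delta_{s,R}(\rho^k_{t+s})^2\le\e .
\]
The function $\Delta_{s,R}$ involves a finite-dimensional space of observables. It is therefore continuous, and by \eqref{h2} we may replace $\rho^k_{t+s}$ by $\rho^k_t\circ\tau_s$. Letting $k\to\infty$, and then $R\to\infty$ by monotone convergence, we get
\[
\int\Delta_{s,\infty}(\nu\circ\tau_s)^2\dd m(\nu)\le\e .
\]
As $s\to\pm\infty$, $\Delta_{s,\infty}(\nu\circ\tau_s)$ converges uniformly in $\nu$ to
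\[
\sup\big\{|\nu\big(a_\pm(f)X-Xa_\pm(e^{\beta h}f)\big)|:\ X\text{ odd},\ \|X\|\le1\big\}.
\]
Since $\e$ is arbitrary, this function vanishes $m$-almost everywhere. Being lower semicontinuous, it vanishes on the support of $m$. This holds for each $f$, so every point of the support is thermal for $\tau$. Every neighbourhood of such a point contains some $\rho^k_t$, $t\in I_k$, for all large $k$ in the subsequence.
\end{proof}

\subsection{Heating}

The functionals $\langle Y\Omega,\cdot\,Y\Omega\rangle$, with $Y$ in the commutant of the GNS representation of $G^\circ$, are bounded by multiples of $G^\circ$. Taking their even parts, we see that states with $S<\infty$ are norm dense among normal states. Both $\rho_t(X)$ and $W(T)/T$ are Lipschitz in $\rho$, uniformly in time, and the former uniformly in $\w$. So in proving (ii) and (iii) we may assume $S(\rho)<\infty$.

\begin{proof}[Proof of part (ii)]
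If there is no such $w$, there are states $\rho^k$ of finite entropy and times $T_k\ge k(1+S(\rho^k))$ at which the work is at most $T_k/k$. By \eqref{balance}, $S(\rho^k)+S(\rho^k_{T_k})=o(T_k)$. Fix a period of $H(t)$ of length at least $1$, and let $I_k$ be the set of its multiples in $[0,T_k]$. Then \eqref{h1} and \eqref{h2} hold with $\tau^k=\tau$. Proposition \ref{limit} yields a thermal state for $\tau$, against Proposition \ref{thermal}.
\end{proof}

\subsection{The limits in the frequency}

We prove (iii). We shall use that a bounded subset of $\R$ of measure $\lambda$ contains at least $\lambda/2$ points at mutual distances at least $1$.

\subsubsection{High frequencies}

Let $\bar v_x$ be the mean of $v_x$. The observable $J_x=i[H(t),n_x]$ is local and independent of $t$. An integration by parts gives
\[
W(T)=O(1)-\sum_x\int_0^T(v_x(\w t)-\bar v_x)\,\rho_t(J_x)\dd t .
\]
The derivative of $\rho_t(J_x)$ is bounded uniformly in $\w$. A second integration by parts then gives $|W(T)|\le C(1+T/\w)$ for $\w\geq1$.

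Let $\bar\tau$ be the dynamics of $H_0+\bar V$ and $\tau'_s=\tau_t^{-1}\tau_{t+s}$. Duhamel's formula reads
\[
\tau'_sX-\bar\tau_sX=\sum_x\int_0^s\big(v_x(\w t+\w u)-\bar v_x\big)\,\tau'_u\big(i[n_x,\bar\tau_{s-u}X]\big)\dd u .
\]
The last factor is bounded and equicontinuous in $u$, uniformly in $t$ and $\w$. So the integral tends to zero as $\w\to\infty$, uniformly in $t$.

If \eqref{high} fails, there are $\gamma>0$, $\w_k\to\infty$ and $T_k\to\infty$ such that $|\rho^k_t(X)-\bar G(X)|\ge\gamma$ on a subset of $[0,T_k]$ of measure at least $\gamma T_k$. Choose $I_k$ in this subset with $|I_k|\ge\gamma T_k/2$. The two estimates above give \eqref{h1} and \eqref{h2}, with limit $\bar\tau$. By Propositions \ref{limit} and \ref{thermal}, $\rho^k_{t_k}\to\bar G$ along a subsequence with $t_k\in I_k$, a contradiction.

\subsubsection{Low frequencies}

We first show that, for every $X$,
\begin{equation}\label{mean}
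\lim_{\w\to0}\limsup_{T\to\infty}\frac1T\int_0^T|\rho_t(X)-G_{\w t}(X)|\dd t=0 .
\end{equation}
Otherwise there are $\gamma>0$, $\w_k\to0$ and $T_k\ge1/\w_k$ such that the integrand is at least $\gamma$ on a subset of $[0,T_k]$ of measure at least $\gamma T_k$. Cut the circle into $\lceil\w_k^{-1/2}\rceil$ equal arcs. In this subset we can choose $I_k$ with $|I_k|\ge c\,\w_k^{1/2}T_k$, $c>0$, so that all the phases $\w_kt$, $t\in I_k$, lie in one arc.

Along a subsequence these arcs shrink to a point $\f$. Then \eqref{h2} holds, with $\tau$ the dynamics of $H_0+V(\f)$. The trivial bound $|W(T)|\le C\w T$ and \eqref{balance} give \eqref{h1}. Hence $\rho^k_{t_k}\to G_\f$ along a further subsequence. This is a contradiction, because $G_\f$ is continuous in $\f$.

By the perturbation theory of KMS states \cite[\S5.4.1]{BR}, $G_\f(V'(\f))$ is the derivative of the free energy of $H_0+V(\f)$ relative to $H_0$. Its integral over a period is therefore zero. Applying \eqref{mean} to the $n_x$, we improve the trivial bound to
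\begin{equation}\label{rev}
\limsup_{T\to\infty}|W(T)|/T=o(\w)\qquad(\w\to0).
\end{equation}
In other words, the work per cycle vanishes in the limit.

Suppose finally that \eqref{low} fails. Then there are $\gamma>0$, $\w_k\to0$, $\f_k\to\f$ and, for each $k$, arbitrarily large $N_k$ such that $|\rho^k_t(X)-G_{\f_k}(X)|\ge\gamma$ for at least $\gamma N_k$ of the times $t=(\f_k+2\pi n)/\w_k$, $1\le n\le N_k$. Let $I_k$ be the set of these times and $T_k=2\pi(N_k+1)/\w_k$. By \eqref{rev} and \eqref{balance} we can take $N_k$ so large that \eqref{h1} holds, and \eqref{h2} holds as before. Again $\rho^k_{t_k}\to G_\f$ along a subsequence, a contradiction. The Theorem is proved. \qed

\appendix

\section{A thermalising channel}\label{app}

We prove Lemma \ref{channel} by slowly exchanging the wave packet with a thermal copy of the half-line.

In the spectral representation $L^2((-2,2),\mathrm dE)$ of its half-line, $f$ is smooth with compact support. Choose a real $\chi\in C_c^\infty(-2,2)$ equal to $1$ on that support, and put $p=(2\pi)^{-1/2}\chi\in\cD$ and $p_u=e^{-iuh}p$. Choose a real $\theta\in C_c^\infty(-1,1)$ with $\theta(0)=\pi/2$.

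Enlarge $\fA$ to the CAR algebra over $\ell^2(\Z)\oplus\fh$, and call $b(\cdot)$ the new annihilation operators. Let $\tilde H_0$ be the sum of $H_0$ and its copy, and $G^b$ the KMS state of the copy. As $G^b$ is even, the formula $\mathsf E(XY)=G^b(Y)X$, for $X\in\fA$ and $Y$ in the algebra of the $b$'s, defines a conditional expectation onto $\fA$. The state $G^\circ\circ\mathsf E$ is KMS for $\tilde H_0$. For a large $L$ set
\[
Q_r=\int\theta(u/L)\big(c^*(p_{u+r})b(p_u)-b^*(p_u)c(p_{u+r})\big)\dd u,\qquad\Phi_r(X)=\mathsf E\big(e^{-Q_r}Xe^{Q_r}\big).
\]
The maps $\Phi_r$ are conjugate to each other by the dynamics of $H_0$, which preserves $G^\circ$. So it is enough to prove (1) and (2) for $r=0$. We write $Q=Q_0=\int\theta(u/L)q_u\dd u$.

\medskip\noindent
{\it Proof of (1).} By monotonicity, the entropy of $\nu\circ\mathsf E$ relative to $G^\circ\circ\mathsf E$ equals $S(\nu)$. Apply \eqref{ep} in the enlarged algebra and restrict to $\fA$. With $Q'=[\tilde H_0,Q]$ this gives
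\[
S(\nu\circ\Phi_0)\le S(\nu)+\beta\int_0^1\nu\circ\mathsf E\big(e^{-\lambda Q}Q'e^{\lambda Q}\big)\dd\lambda\le S(\nu)+\beta\,\|[Q,Q']\| ,
\]
because $Q'$ is linear in $b,b^*$ and so $\mathsf E(Q')=0$. Since $[\tilde H_0,q_u]=i\partial_uq_u$, we have $Q'=-iL^{-1}\int\theta'(u/L)q_u\dd u$. By antisymmetry,
\[
[Q,Q']=\frac{-i}{2L}\iint\Big(\theta(\tfrac uL)\theta'(\tfrac{u'}L)-\theta(\tfrac{u'}L)\theta'(\tfrac uL)\Big)[q_u,q_{u'}]\dd u\dd u' .
\]
The factor in parentheses is $O(|u-u'|/L)$ and is supported in $[-L,L]^2$. Moreover $\|[q_u,q_{u'}]\|\le C|\langle p_u,p_{u'}\rangle|$, which decays rapidly in $u-u'$. Hence $\|[Q,Q']\|=O(1/L)$.

\medskip\noindent
{\it Proof of (2).} Let $\Theta=\int\theta(u/L)|p_u\rangle\langle p_u|\dd u$. For $\psi\in\fh$ the CAR give $[Q,c(\psi)]=-b(\Theta\psi)$ and $[Q,b(\psi)]=c(\Theta\psi)$, so that
\[
e^{-Q}c(\psi)e^{Q}=c(\cos\Theta\,\psi)+b(\sin\Theta\,\psi).
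\]
Let $\psi$ be $f$ or $e^{\beta h}f$. By dominated convergence and Fourier inversion, $\Theta\psi\to\frac\pi2\chi^2\psi=\frac\pi2\psi$ as $L\to\infty$. By the spectral theorem $\cos\Theta\,\psi\to0$ and $\sin\Theta\,\psi\to\psi$. With $\tilde X=e^{-Q}Xe^Q$ we get
\[
\Phi_0Z_0(X)=\mathsf E\big(b(f)\tilde X-\tilde Xb(e^{\beta h}f)\big)+o(1)\|X\| .
\]
The first term vanishes for every odd $\tilde X$. It suffices to check this on products $X_1Y$, with $X_1\in\fA$ and $Y$ in the algebra of the $b$'s. If $X_1$ is even and $Y$ odd, it is the KMS condition for $G^b$. If $X_1$ is odd and $Y$ even, it follows from the evenness of $G^b$. We now fix $L$ so that (1) and (2) hold.

\medskip\noindent
{\it Proof of (3).} The observable $Z=Z_s(X)$ is even, so it commutes with the $b$'s, and $\|\Phi_rZ-Z\|\le\|[Q_r,Z]\|$. For $|u|\le L$, the commutators of $Z$ with $c(p_{u+r})$ and $c^*(p_{u+r})$ are bounded in terms of the scalar products of $p_{u+r}$ with $f_s$, $e^{\beta h}f_s$ and finitely many $\delta_x$. These decay rapidly in $r$.

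\medskip\noindent
{\it Proof of (4).} Extend $\tau_t$ by letting it fix the $b$'s. It then commutes with $\mathsf E$. Let $r>0$ and $T\ge t$, the other case being symmetric. With $k$ the function associated with $p$ in \eqref{cook},
\[
\|\tau_Tc(p_{u+r+T-t})-\tau_tc(p_{u+r})\|=\|a_T(p_{u+r-t})-a_t(p_{u+r-t})\|\le|g|\int_{u+r}^\infty|k(t')|\dd t' .
\]
Integrating over $|u|\le L$, we bound $\|\tau_TQ_{r+T-t}-\tau_tQ_r\|$ by a rapidly decaying function of $r$, independent of the fields and of $\w$. The two maps in (4) differ by at most twice this quantity. \qed

\end{document}
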